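# Quasi-Long-Range Order for Hard-Core Bosons in Quasiperiodic and Ergodic Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ground state of hard-core bosons on $\mathbb Z$, or equivalently of the XX spin chain, in an ergodic potential. At almost every Fermi energy with zero Lyapunov exponent, we prove that the one-body density matrix decays like $\ell^{-1/2+o(1)}$ at distance $\ell$. At every energy with positive exponent it decays exponentially. For the almost Mathieu potential with any irrational frequency, this proves the transition from a quasi-condensate to a Bose glass observed numerically by Cai, Chen, and Wang. For Diophantine frequencies we find the arithmetic threshold on the filling at which the exponent $1/2$ breaks down.

The power law is a case of a theorem on reflectionless operators. Squaring the matrix Borel transform, we show that these operators blow up to the free Dirac operator, uniformly in the lattice site. An exact factorization then turns the indefinite determinant giving the correlation into a positive one.

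## 1. Introduction

Interacting bosons in one dimension are not expected to condense, even at zero temperature. Their phase correlations should instead decay like a power of the distance, with exponent $1/2$ for impenetrable particles. In a homogeneous medium this is a classical theorem on Toeplitz determinants. A quasiperiodic potential destroys the Toeplitz structure and typically opens a dense set of spectral gaps. We ask whether the power law survives, and which spectral property decides this.

### 1.1. Hard-core bosons and main results

Let $V$ be a bounded real sequence and $E\in\mathbb R$. The Hamiltonian is
$$
\mathbb H=-\sum_k(\sigma_k^+\sigma_{k+1}^-+\sigma_k^-\sigma_{k+1}^+)+\sum_k(V_k-E)\sigma_k^+\sigma_k^- .
$$
Its one-particle operator on $\ell^2(\mathbb Z)$ is, after a change of signs,
$$
(Hu)_k=u_{k+1}+u_{k-1}+V_ku_k .
$$
The *one-body density matrix* $\rho(a,b)$ is the infinite-volume limit of $\langle\sigma_a^+\sigma_b^-\rangle$ in ground states of open chains with definite particle number. It is nonnegative by the Perron–Frobenius theorem. If $E$ is not an eigenvalue of $H$, the finite-volume Fermi projections converge strongly, so the limit exists. The formula of Lieb, Schultz, and Mattis [LSM] then reads, for $a<b$,
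$$
2\rho(a,b)=|\det A|,\qquad A=(U_{jk})_{a<j\le b,\ a\le k<b},\qquad U=\operatorname{sgn}(H-E). \tag{1.1}
$$

For constant $V$ and $E$ inside the band, $\rho$ decays like $|a-b|^{-1/2}$ [Mc, BM]. The continuum problem goes back to Lenard [Le], and both belong to Fisher–Hartwig theory [DIK, CK]. For random potentials, exponential decay was proved by Klein and Perez [KP]. Sims and Warzel [SiW] and Seiringer and Warzel [SeW] deduced it from dynamical localization. For small quasiperiodic potentials the fermionic two-point function is understood [BGM], but it gives only the entries of $A$, a matrix of growing size.

The main example is the almost Mathieu operator (AMO), with $V_k=2\lambda\cos2\pi(\theta+k\alpha)$. We denote its spectrum by $\Sigma$. Its integrated density of states $N(E)$ is the filling. Cai, Chen, and Wang [CCW] found numerically a transition from power decay to exponential decay at $\lambda=1$. Ribeiro, Haque, and Lazarides [RHL] found, for potentials with mobility edges, that the behavior depends on whether the states at the Fermi energy are extended. We state their predictions as follows.

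**Problem 1.1.** Does $\rho$ decay with the exponent $1/2$ when $E$ lies in the absolutely continuous spectrum of a quasiperiodic operator, and exponentially when the Lyapunov exponent at $E$ is positive?

To our knowledge, the first half was open for every aperiodic quasiperiodic potential, however small. We answer both halves.

**Theorem 1.1.** *Consider the AMO with any irrational $\alpha$.*

1. *If $0<\lambda<1$, then for Lebesgue almost every filling $N(E)\in(0,1)$,*
$$
\lim_{\ell\to\infty}\frac{\log\rho(a,a+\ell)}{\log\ell}=-\frac12, \tag{1.2}
$$
*uniformly in $a\in\mathbb Z$ and $\theta\in\mathbb T$.*
2. *If $\lambda>1$, then for every $E$ and almost every $\theta$, $\ \limsup_{\ell\to\infty}\ell^{-1}\log\rho(0,\ell)\le-\log\lambda$.*

Since $\rho\ge0$, the law (1.2) shows that the largest eigenvalue of $(\rho(a,b))_{1\le a,b\le\ell}$ is $\ell^{1/2+o(1)}$. Indeed, row sums bound it from above and the constant vector bounds it from below. This is quasi-condensation.

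The dichotomy holds for all ergodic potentials. Let $V_k=v(\mathsf T^k\theta)$, where $\mathsf T$ is an invertible ergodic transformation of a probability space and $v$ is bounded and measurable. Let $L(E)$ be the Lyapunov exponent.

**Theorem 1.2.**

1. *For almost every $\theta$, (1.2) holds uniformly in $a$ at every Lebesgue density point $E$ of $\{L=0\}$.*
2. *If $L(E)>0$, then $\limsup_{\ell\to\infty}\ell^{-1}\log\rho(0,\ell)\le-L(E)$ for almost every $\theta$.*

Part (2) needs no localization, so it also covers singular continuous spectrum.

### 1.2. The exceptional fillings

The exceptional set in Theorem 1.1(1) contains more than the gap labels. Suppose that $\alpha$ is Diophantine, so that $\|l\alpha\|_{\mathbb R/\mathbb Z}\ge c|l|^{-\tau}$ for $l\ne0$, and put
$$
\delta(E)=\limsup_{|l|\to\infty}\frac{-\log\|N(E)-l\alpha\|_{\mathbb R/\mathbb Z}}{|l|}.
$$

**Theorem 1.3.** *Consider the AMO with $0<\lambda<1$ and Diophantine $\alpha$. Let $N(E)\notin\alpha\mathbb Z+\mathbb Z$.*

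1. *If $\delta(E)<|\log\lambda|$, then (1.2) holds uniformly in $a$ and $\theta$.*
2. *If $\delta(E)>|\log\lambda|$, then for almost every $\theta$,*
$$
\liminf_{\ell\to\infty}\frac{\log\rho(0,\ell)}{\log\ell}\le\frac12-\frac{\delta(E)}{|\log\lambda|}<-\frac12 .
$$

We do not treat the borderline cases $\lambda=1$ and $\delta(E)=|\log\lambda|$, and we do not determine the amplitude in (1.2).

### 1.3. Reflectionless operators and the squared Borel transform

Write $R(z)=(H-z)^{-1}$. For $z\in\mathbb C^+$, let $u^\pm$ be the solutions of $Hu=zu$ that are square summable at $\pm\infty$. The functions
$$
m_k^+=-u^+_{k+1}/u_k^+,\qquad m_k^-=u^-_{k+1}/u_k^-
$$
are Herglotz. We call $H$ *reflectionless* on a Borel set $S$ if $m_k^+(x+i0)=-\overline{m_k^-(x+i0)}$ for almost every $x\in S$. This condition does not depend on $k$.

**Theorem 1.4.** *Let $H$ be reflectionless on $S$, and let $E$ be a Lebesgue density point of $S$. Then $E$ is not an eigenvalue, and (1.2) holds. The convergence is uniform in $a$ and over all such $H$ with a common bound on $V$.*

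One step of our proof resembles the work of Wang and Zhou [WZ] on Fourier decay. They square the Borel transform of a reflectionless measure and obtain a sum of poles at the gap edges. When the density is compared with its Poisson regularization, the unknown real part has a favorable sign, and conservation of mass upgrades the one-sided comparison to an integral estimate.

We work with the matrix Borel transform. Let $\Gamma_k\xi=\xi_1\delta_k+\xi_2\delta_{k+1}$ for $\xi\in\mathbb C^2$, and set
$$
M_k(z)=2\Gamma_k^*R(z)\Gamma_k-\begin{pmatrix}0&1\\1&0\end{pmatrix}=X_k(z)+iY_k(z),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
The real symmetric matrix $Y_k>0$ is the Poisson integral of $\mu_k=2\pi\Gamma_k^*\mathbf 1_{(\cdot)}(H)\Gamma_k$. Let $W_k$ be the density of the absolutely continuous part of $\mu_k$. Here the square has no poles at all, by the classical identity $(JM_k)^2=I$. For this reason we need no summability condition on the gaps.

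Take $E=0$, fix $k$ and $\varepsilon>0$, and put
$$
Y=Y_k(i\varepsilon),\qquad\kappa=\sqrt{\det Y},\qquad\omega(\varepsilon)=\frac1\pi\int_{\mathbb R\setminus S}\frac{\varepsilon\,dx}{x^2+\varepsilon^2},
$$
$$
B(p)=W_k(\varepsilon p)^{1/2}Y^{-1/2},\qquad \nu(\cdot)=\varepsilon^{-1}Y^{-1/2}\mu_k(\varepsilon\,\cdot)Y^{-1/2}=B^TB\,dp+\nu_{\rm s}.
$$

**Theorem 1.5.** *If $H$ is reflectionless on $S$, then for all $k$ and $\varepsilon$,*
$$
(1-\omega(\varepsilon))^2\le\kappa\le1,\qquad
\int_{\mathbb R}\frac{\|B(p)-I\|_{\rm HS}^2\,dp+\operatorname{tr}\nu_{\rm s}(dp)}{\pi(1+p^2)}\le4\omega(\varepsilon).
$$

If $0$ is a density point of $S$, then $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. The rescaled measure then becomes flat, at a rate independent of the site.

### 1.4. Main difficulty and outline of the proofs

Theorem 1.5 shows that near any bond, $H/\varepsilon$ resembles the Dirac operator $J\partial_s$. Each energy scale between $1/\ell$ and $1$ therefore contributes a definite amount to $-\log|\det A|$. The contributions are nonnegative, so Fatou's lemma bounds $\rho$ from above.

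The difficulty is the lower bound. The matrix $A$ is indefinite, and one very small singular value would change the exponent. Theorem 1.3(2) shows that this does happen. No limit theorem for the distribution of singular values can exclude it.

We use the relation $UH=|H|$ to factor $\det A$ into the determinant of a compression of $|H|$ and a $2\times2$ determinant. For the first factor, Fatou's lemma works in the opposite direction and gives the lower bound $\ell^{1/2-o(1)}$. The second factor is a boundary term. A conservation law moves it to the single scale $1/\ell$, where it can be computed and equals $\ell^{-1+o(1)}$.

Several ingredients have precedents. A compressed square root of a Jacobi matrix appears in the formula of Chelkak, Hongler, and Mahfouf for the magnetization of layered Ising models [CHM]. The conservation law is a discrete relative of the Pohozaev identity for the half-Laplacian [RS]. The normal-family argument in Section 3.3 is of the kind used for bulk universality in [ALS, ELS]. The two constants $1/8$ in Section 3.2 reflect the Landau–Widom law [LW] and the phase shift $\pi/8$ of the Cauchy process [KKMS].

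## 2. Blow-up of reflectionless operators

In Sections 2 and 3 we take $E=0$. Let $Q_k$ project onto $\{j>k\}$. For $a<b$, put $\ell=b-a$ and $\Lambda=\{a+1,\dots,b-1\}$. Let $\chi_-,\chi,\chi_+$ project onto $\{j\le a\}$, $\Lambda$, and $\{j\ge b\}$. A subscript $\Lambda$ denotes compression to $\ell^2(\Lambda)$. We write $H_\varepsilon=H/\varepsilon$.

### 2.1. The squared Borel transform

*Proof of Theorem 1.5.* Since $[H,Q_k]=\Gamma_kJ\Gamma_k^*$, we have
$$
(H-z)Q_kR\Gamma_k=Q_k\Gamma_k+\Gamma_kJ\Gamma_k^*R\Gamma_k=\tfrac12\Gamma_k(I+JM_k).
$$
Hence
$$
(2Q_k-1)R(z)\Gamma_k=R(z)\Gamma_kJM_k(z). \tag{2.1}
$$
Applying this twice gives $(JM_k)^2=I$. As $M_k$ is symmetric, this means $\det M_k=-1$. Its imaginary and real parts are
$$
\operatorname{tr}(Y_k^{-1/2}X_kY_k^{-1/2})=0,\qquad\det Y_k=1+\det X_k. \tag{2.2}
$$
A real symmetric traceless matrix has nonpositive determinant. Thus $\det X_k\le0$ and $\kappa\le1$.

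Let $w=u_k^-u_{k+1}^+-u_{k+1}^-u_k^+$. From $R_{ij}=u^-_{\min(i,j)}u^+_{\max(i,j)}/w$ one computes
$$
R_{kk}=\frac{-1}{m_k^++m_k^-},\qquad 1-\det Y_k=\left|\frac{\overline{m_k^+}+m_k^-}{m_k^++m_k^-}\right|^2. \tag{2.3}
$$
So $\det W_k=1$ almost everywhere on $S$.

The matrix $B(p)$ is similar to a nonnegative matrix. Hence $\operatorname{tr}B\ge2\sqrt{\det B}\ge0$, and $\det B(p)=1/\kappa$ for almost every $p$ with $\varepsilon p\in S$. By the definition of $Y$, the mass of $\nu$ is fixed: $\int\nu(dp)/(\pi(1+p^2))=I$. The integral in the theorem therefore equals
$$
4-2\int\frac{\operatorname{tr}B(p)}{\pi(1+p^2)}\,dp\le4-4\kappa^{-1/2}(1-\omega(\varepsilon)).
$$
It is nonnegative, which gives the lower bound on $\kappa$. Using $\kappa\le1$ gives the bound $4\omega(\varepsilon)$. ∎

A *blow-up sequence* is a sequence of data $(H,S,k,\varepsilon)$ with $H$ reflectionless on $S$, $0<\varepsilon\le1$, and $\omega(\varepsilon)\to0$. We suppress its index. Along such a sequence, $\kappa\to1$ and $B\to I$ locally in measure.

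**Lemma 2.1.** *Along a blow-up sequence, $Y^{-1/2}M_k(\varepsilon\zeta)Y^{-1/2}\to iI$ locally uniformly in $\zeta\in\mathbb C^+$. If $0$ is a density point of $S$ and $0<\eta<1$, there are $\varepsilon_\eta$ and $C_\eta$, depending only on $S$ and $\eta$, such that*
$$
Y_k(it\varepsilon)\le2t^{-\eta}Y_k(i\varepsilon),\qquad\operatorname{Im}R_{kk}(it)\le C_\eta t^{-\eta}\qquad(0<t\le1,\ \varepsilon\le\varepsilon_\eta). \tag{2.4}
$$
*In particular, $0$ is not an eigenvalue.*

*Proof.* The imaginary part is the Poisson integral of $\nu$, which tends to $I$ by Theorem 1.5. Thus $\det Y_k(\varepsilon\zeta)\to1$. By (2.2), the symmetric traceless matrix $Y_k^{-1/2}X_kY_k^{-1/2}$ at $\varepsilon\zeta$ has determinant tending to zero, so it tends to zero.

At a density point it follows that $Y_k(it\varepsilon)\le2^\eta Y_k(i\varepsilon)$ for $\frac12\le t\le1$ and all small $\varepsilon$, uniformly in $H$ and $k$. Iteration gives (2.4). ∎

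### 2.2. The Dirac limit

Let $\mathcal K=L^2(\mathbb R;\mathbb C^2)$. We identify a function $v(s)$ with its unitary transform
$$
\hat v(p)=(2\pi)^{-1/2}\int e^{psJ}v(s)\,ds .
$$
Then $D=J\partial_s$ is multiplication by $p$.

Let $\varphi_j(z)\in\mathbb C^2$ solve $H\varphi=z\varphi$ with $\varphi_k=e_1$ and $\varphi_{k+1}=e_2$. Then
$$
\delta_j=\varphi_j^1(H)\delta_k+\varphi_j^2(H)\delta_{k+1}. \tag{2.5}
$$
The spectral theorem therefore gives a contraction $\mathcal V_k:\ell^2(\mathbb Z)\to\mathcal K$ with
$$
\mathcal V_k\,\psi(H_\varepsilon)\Gamma_k\xi=\sqrt{\varepsilon/2\pi}\;\psi(p)\,W_k(\varepsilon p)^{1/2}\xi .
$$
Both $\mathcal V_k$ and $\mathcal V_k^*$ intertwine $\psi(H_\varepsilon)$ and $\psi(D)$, for every bounded Borel function $\psi$.

Along a blow-up sequence, we say that bounded vectors $f\in\ell^2$ converge *weakly* to $v\in\mathcal K$ if $\mathcal V_kf\rightharpoonup v$. They converge *strongly* if $\|f-\mathcal V_k^*v\|\to0$. Expanding this norm shows that weak convergence together with $\|f\|\to\|v\|$ implies strong convergence. The inner product of a strongly convergent and a weakly convergent sequence converges to that of the limits.

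**Lemma 2.2.** *Along a blow-up sequence, for every $v\in\mathcal K$,*
$$
\|\mathcal V_k^*v\|\to\|v\|,\qquad\|Q_k\mathcal V_k^*v-\mathcal V_k^*\mathbf 1_{s>0}v\|\to0 .
$$

*Proof.* For nonreal $\zeta$, put
$$
e(\zeta,\xi)=\sqrt{2\pi/\varepsilon}\,(H_\varepsilon-\zeta)^{-1}\Gamma_kY^{-1/2}\xi .
$$
Its image under $\mathcal V_k$ is $B(p)\xi/(p-\zeta)$, and inner products of such vectors are integrals against $\nu$. By Theorem 1.5, finite sums of the $e(\zeta,\xi)$ converge strongly, with their norms, to the corresponding sums of $\xi/(p-\zeta)$. These sums are dense in $\mathcal K$, which proves the first claim.

We have $Y^{1/2}J=\kappa JY^{-1/2}$. So (2.1) and Lemma 2.1 give
$$
(2Q_k-1)e(\zeta,\xi)=e(\zeta,\pm iJ\xi)+o(1)\qquad(\pm\operatorname{Im}\zeta>0).
$$
Multiplication by $\operatorname{sgn}s$ acts on $\xi/(p-\zeta)$ in the same way. ∎

We also need the decay of Weyl solutions. Let $y=\operatorname{Im}z$ and $\Psi_j=\sum_{i>j}|u_i^+|^2$. Green's formula gives
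$$
y\Psi_j=|u_j^+|^2\operatorname{Im}m_j^+\le\tfrac12(\Psi_{j-1}-\Psi_{j+1}). \tag{2.6}
$$
Thus $\Psi_{j+1}\le\Psi_{j-1}/(1+2y)$. The same holds for $u^-$ toward $-\infty$.

**Lemma 2.3.** *Suppose that $\varepsilon\le1$, $\omega(\varepsilon)\to0$, and $\varepsilon\ell\to\infty$. On $\mathcal K\oplus\mathcal K$, put*
$$
\mathcal I(v_1,v_2)=\mathcal V_a^*v_1+\mathcal V_{b-1}^*v_2,\qquad\chi_\infty=\mathbf 1_{s>0}\oplus\mathbf 1_{s<0}.
$$
*Then $\|\mathcal Iv\|\to\|v\|$ and $\|\chi\mathcal Iv-\mathcal I\chi_\infty v\|\to0$ for every $v$.*

*Moreover, if $Z$ and $Z_\infty$ are nonnegative operators with $\liminf\langle\mathcal Iv,Z\mathcal Iv\rangle\ge\langle v,Z_\infty v\rangle$ for all $v$, then $\liminf\operatorname{Tr}Z\ge\operatorname{Tr}Z_\infty$.*

*Proof.* On each side of the bond, $e(\zeta,\xi)$ is a multiple of a Weyl solution. By (2.6), its mass at distance more than $\ell/3$ from the bond tends to zero. By density the same holds for $\mathcal V_k^*v$. The first two claims now follow from Lemma 2.2. For the last one, note that $\mathcal I$ maps a finite orthonormal system to an asymptotically orthonormal system. ∎

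### 2.3. The volume term

**Lemma 2.4.** *If $0$ is a density point of $S$, then $\operatorname{Tr}(\chi\log|H|)\ge-o(\log\ell)$, with the uniformity stated in Theorem 1.4.*

*Proof.* Put $\Theta(y)=\operatorname{Tr}(\chi\log|H-iy|)$, so that $\Theta'(y)=\sum_{j\in\Lambda}\operatorname{Im}R_{jj}(iy)$. Let a dot denote $\partial_z$. From $(H-z)\dot u^+=u^+$ we obtain $R_{jj}=\beta_j-\beta_{j-1}$, where
$$
\beta_j=\frac{u_j^-\dot u^+_{j+1}-u^-_{j+1}\dot u_j^+}{w}=\partial_z\log u_j^+-R_{jj}\dot m_j^+ .
$$
Hence $\Theta'=\operatorname{Im}(\beta_{b-1}-\beta_a)$.

We have $|R_{jj}\dot m_j^+|\le y^{-3}$. Both $\Theta(y)$ and $\log|u_a^+/u_{b-1}^+|$ equal $|\Lambda|\log y+o(1)$ as $y\to\infty$. They therefore differ by at most $1$ at $y=1$. Since $\operatorname{Im}m_j^+(i)\asymp1$, (2.6) gives
$$
\Theta=\tfrac12\log(\Psi_a/\Psi_{b-1})+O(1)\qquad\text{at }y=1 .
$$

For $y\le1$, we use (2.6) to write
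$$
\operatorname{Im}\beta_j=-\tfrac12\partial_y\log(y\Psi_j)-\operatorname{Im}\Big[\Big(R_{jj}-\frac{i}{2\operatorname{Im}m_j^+}\Big)\dot m_j^+\Big].
$$
By (2.3) and the bound $|\dot m_j^+|\le\operatorname{Im}m_j^+/y$, the last term has modulus at most $\sqrt{1-\det Y_j(iy)}/(2y)$. This is $o(1/y)$ uniformly in $j$, by Theorem 1.5. Integrating and using $\Psi_a\ge\Psi_{b-1}$, we obtain $\Theta(\ell^{-2})\ge-o(\log\ell)$.

Finally, (2.4) gives $\Theta(\ell^{-2})-\Theta(0)\le C\ell\int_0^{\ell^{-2}}y^{-1/4}dy\to0$. ∎

## 3. The decay exponent

### 3.1. An exact factorization

In this subsection $V$ is any bounded potential for which $0$ is not an eigenvalue, and $\ell\ge2$. Take $\varphi$ as in (2.5) with $k=a$. For real $f,f'$ supported in $[a,b]$, define
$$
q(f)=\sum_jf_j\varphi_j(0)\in\mathbb R^2,\qquad\Omega(f,f')=f_b\,(Uf')_b-f'_b\,(Uf)_b .
$$
Let $\mathcal N$ be the space of such $f$ with $\chi Uf=0$.

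**Proposition 3.1.** *The map $q:\mathcal N\to\mathbb R^2$ is bijective. For every basis $f^1,f^2$ of $\mathcal N$,*
$$
2\rho(a,b)=\det(|H|_\Lambda)\,\frac{|\Omega(f^1,f^2)|}{|\det(q(f^1),q(f^2))|}, \tag{3.1}
$$
$$
\Omega(f^1,f^2)=\langle Uf^1,[U,Q_a]\,Uf^2\rangle . \tag{3.2}
$$
*For an orthonormal basis,*
$$
2\rho(a,b)\le|\Omega(f^1,f^2)|\le\|\chi_+U\chi_-\| . \tag{3.3}
$$

*Proof.* On $\mathbb R^{[a,b]}$, the kernel of $q$ contains $H\mathbb R^\Lambda$. Both spaces have dimension $\ell-1$, so they coincide. If $f=Hg\in\mathcal N$ with $g\in\mathbb R^\Lambda$, then $\langle g,|H|g\rangle=\langle g,Uf\rangle=0$, so $f=0$. Thus $q$ is injective on $\mathcal N$. Since $\dim\mathcal N\ge2$, it is bijective.

Define
$$
\mathcal Tf=(\chi Uf,\ (Uf)_b,\ f_b),\qquad\mathcal S(g,c)=Hg+c_1f^1+c_2f^2,
$$
as maps between $\mathbb R^{[a,b]}$ and $\mathbb R^\Lambda\oplus\mathbb R^2$. Expansion along the last row gives $|\det\mathcal T|=|\det A|$. The product $\mathcal T\mathcal S$ is block triangular, and
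$$
|\det\mathcal T\mathcal S|=\det(|H|_\Lambda)\,|\Omega(f^1,f^2)| .
$$
For arbitrary $f^1,f^2\in\mathbb R^{[a,b]}$, the number $\det\mathcal S$ is an alternating form on the quotient by $\ker q$. It is therefore a multiple of $\det(q(f^1),q(f^2))$. The choice $\delta_{b-1},\delta_b$ shows that the multiple is $\pm1$. This proves (3.1).

Put $h^i=Uf^i$. Since $\chi_+f^i=f_b^i\delta_b$,
$$
\Omega(f^1,f^2)=\langle h^2,\chi_+Uh^1\rangle-\langle h^1,\chi_+Uh^2\rangle=\langle h^1,[U,\chi_+]h^2\rangle .
$$
Because $\chi h^i=0$, we may replace $\chi_+$ by $Q_a$, which gives (3.2). We may also replace the commutator by $\chi_-U\chi_+-\chi_+U\chi_-$, which gives the second inequality in (3.3).

For an orthonormal basis, $|\det\mathcal T|$ is $|\Omega|$ times the modulus of the determinant of the contraction $\chi U|_{\mathcal N^\perp}$. This gives the first inequality. ∎

### 3.2. The intermediate scales

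Let $s_1\ge\dots\ge s_\ell$ be the singular values of $A$. They are at most $1$.

**Proposition 3.2.** *For each $\eta>0$ there are $c_\eta,C_\eta>0$ with the following property. Let $H$ be reflectionless on $S$, with $0$ not an eigenvalue. Let $t$ be the measure, with respect to $d\varepsilon/\varepsilon$, of the set*
$$
\{\varepsilon\le1:\ \omega(\varepsilon)\le c_\eta,\ \varepsilon\ell\ge1/c_\eta\}.
$$
*Then*
$$
s_1\cdots s_{\ell-1}\le C_\eta e^{-(1/2-\eta)t}, \tag{3.4}
$$
$$
\log\det(|H|_\Lambda)\ge\operatorname{Tr}(\chi\log|H|)+(\tfrac12-\eta)t . \tag{3.5}
$$

*Proof.* We express each quantity through an integral of a nonnegative trace against $d\varepsilon/\varepsilon$. It then suffices to bound the lower limit of that trace along the sequences of Lemma 2.3.

After diagonalizing $J$, the space $\mathcal K\oplus\mathcal K$ consists of four copies of $L^2(\mathbb R,dp)$. On each copy, $\chi_\infty$ is one of the two Hardy projections. By the reflection $p\mapsto-p$, it is enough to compute with the projection $\Pi$ onto $H^2(\mathbb C^+)$.

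*Proof of (3.4).* Put $P=\chi-(\chi U\chi)^2$. The matrix $U_\Lambda$ is obtained from $A$ by deleting one row and one column. So $s_{i+2}$ is at most the $i$th singular value of $U_\Lambda$. Expanding the logarithm gives, for every $n$,
$$
-\log(s_1\cdots s_{\ell-1})\ge\sum_{r=1}^n\frac{\operatorname{Tr}P^r-2}{2r}.
$$
Let $\psi$ be the indicator of $\{1<|p|<e\}$. Then
$$
\operatorname{Tr}P^r=\int_0^\infty\operatorname{Tr}\big(\psi(H_\varepsilon)P^r\psi(H_\varepsilon)\big)\frac{d\varepsilon}{\varepsilon}.
$$
By Lemma 2.3, the integrand has lower limit at least $4d_r$, where
$$
d_r=\operatorname{Tr}(\psi P_0^r\psi),\qquad P_0=\Pi-(\Pi\operatorname{sgn}(p)\,\Pi)^2 .
$$

Let $P_0'$ be the reflection of $P_0$. Then $P_0P_0'=0$ and $P_0+P_0'=|[\operatorname{sgn}p,\Pi]|^2$. The last operator is the direct sum of two copies of $\mathsf C^2$, where $\mathsf C$ is the Carleman operator with kernel $1/(\pi(p+p'))$ on $(0,\infty)$. In the variable $\log p$, the operator $\mathsf C$ is a convolution with symbol $1/\cosh\pi x$. Therefore
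$$
d_r=\frac1{2\pi}\int_{\mathbb R}\frac{dx}{\cosh^{2r}\pi x},\qquad\sum_{r\ge1}\frac{d_r}{2r}=-\frac1{2\pi}\int_{\mathbb R}\log|\tanh\pi x|\,dx=\frac18 .
$$
Taking $n$ large proves (3.4).

*Proof of (3.5).* We may assume that $\operatorname{Tr}(\chi\log|H|)$ is finite. The integral representation of the logarithm gives
$$
\log\det(|H|_\Lambda)-\operatorname{Tr}(\chi\log|H|)=\int_0^\infty\operatorname{Tr}\big(\chi(1+|H_\varepsilon|)^{-1}\chi-\mathcal R\big)\frac{d\varepsilon}\varepsilon,
$$
where $\mathcal R=(1+|H_\varepsilon|_\Lambda)^{-1}$ is extended by zero. We have
$$
\langle f,\mathcal Rf\rangle=\max_{g=\chi g}\Big(2\operatorname{Re}\langle f,g\rangle-\|(1+|H_\varepsilon|)^{1/2}g\|^2\Big).
$$
In particular, the operator under the trace is nonnegative.

Define $\mathcal R_\infty$ by the same formula with $D$ and $\chi_\infty$. For $f=\mathcal Iv$, the maximizers $g$ have bounded energy. Any weak limit of $\mathcal I^*g$ lies in the range of $\chi_\infty$. Its energy is at most the lower limit of the energies, since $\mathcal I$ is asymptotically isometric. Hence
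$$
\limsup\langle\mathcal Iv,\mathcal R\mathcal Iv\rangle\le\langle v,\mathcal R_\infty v\rangle .
$$
By Lemma 2.3, it remains to show that $\Pi(1+|p|)^{-1}\Pi-\mathcal R_\infty$ has trace $1/8$ on one copy.

Let $O$ be the outer function in $\mathbb C^+$ with $|O|^2=(1+|p|)^{-1}$. The admissible $g$ form the space $O\cdot H^2$, so $\mathcal R_\infty=O\Pi\bar O$. The trace is thus the squared Hilbert–Schmidt norm of the Hankel operator $(1-\Pi)\bar O\Pi$. By the area formula, it equals
$$
\frac1\pi\iint_{\mathbb C^+}|O'|^2=\frac1{2\pi}\int_{\mathbb R}|O|^2\,d\vartheta,\qquad\vartheta=\arg O .
$$
We may take $\vartheta$ odd. For $p>0$ the conjugate function formula gives
$$
\vartheta(p)=\frac1\pi\int_0^\infty\log\Big(\frac{1+px}{1+p}\Big)\frac{dx}{x^2-1},\qquad\vartheta'(p)=\frac{\log p}{\pi(p^2-1)} .
$$
So $O$ is continuous and of bounded variation on $\mathbb R\cup\{\infty\}$, which justifies the area formula.

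The measure $\vartheta'(p)\,dp$ on $(0,\infty)$ has mass $\pi/4$ and is invariant under $p\mapsto1/p$. Consequently the trace is
$$
\frac1\pi\int_0^\infty\frac{\vartheta'(p)}{1+p}\,dp=\frac18 .\qquad\blacksquare
$$

### 3.3. The last scale

**Proposition 3.3.** *Under the assumptions of Theorem 1.4, there is $\varepsilon=\varepsilon(H,a,b)=\ell^{-1+o(1)}$ such that*
$$
2\rho(a,b)=\Big(\frac1\pi+o(1)\Big)\,\varepsilon\det(|H|_\Lambda)\qquad(\ell\to\infty),
$$
*uniformly in $H$ and $a$.*

*Proof.* It suffices to prove this along a subsequence of any given sequence with $\ell\to\infty$. We work at the bond $k=a$ and put
$$
\phi_j(\zeta)=\sqrt\varepsilon\,Y^{1/2}\varphi_j(\varepsilon\zeta),\qquad K(\zeta',\zeta)=\sum_{j\in\Lambda}\phi_j(\zeta')\phi_j(\zeta)^T .
$$
Note that $\det(\phi_j,\phi_{j+1})=\varepsilon\kappa$. Hence $\operatorname{tr}K(0,0)>2$ for $\varepsilon=4/\ell$ and large $\ell$. By (2.4), this trace tends to zero as $\varepsilon\to0$. We choose $\varepsilon\le4/\ell$ with
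$$
\operatorname{tr}K(0,0)=2 .
$$
This gives a blow-up sequence.

**Step 1. The interval $\Lambda$ converges to $(0,1)$.** Variation of parameters gives, for $a\le j\le b$,
$$
\phi_j(\zeta)=\Big(I+\frac\zeta\kappa\sum_{a<i<j}\phi_i(\zeta)\phi_i(0)^TJ\Big)\phi_j(0).
$$
Put $T(\zeta)=I+\kappa^{-1}\zeta K(\zeta,0)J$. Then $\phi_j(\zeta)=T(\zeta)\phi_j(0)$ for $j=b-1,b$. Gronwall's inequality yields
$$
|\phi_j(\zeta)|\le e^{2|\zeta|/\kappa}|\phi_j(0)|,\qquad\|T(\zeta)\|\le e^{2|\zeta|/\kappa}. \tag{3.6}
$$

Let $\tilde B,\tilde Y$ be the quantities $B,Y$ at the bond $b-1$. Passing to a subsequence, we may assume that $T\to T_\infty$ locally uniformly and that $B,\tilde B\to I$ almost everywhere. Let $\Phi$ be the matrix with columns $\varphi_{b-1},\varphi_b$. By (2.5), $W_{b-1}=\Phi^TW_a\Phi$. Equivalently,
$$
\tilde B^T\tilde B=Z^TT^TB^TB\,TZ,\qquad Z=Y^{1/2}\Phi(0)\tilde Y^{-1/2}.
$$
Thus $(ZZ^T)^{-1}\to T_\infty(p)^TT_\infty(p)$ for almost every real $p$. Since $Z$ does not depend on $p$ and $T_\infty(0)=I$, the matrix $T_\infty(p)$ is a rotation.

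We can therefore write $T_\infty=t_1I+t_2J$, where $t_1+it_2$ is a zero-free entire function of exponential type. It follows that $T_\infty(\zeta)=e^{c\zeta J}$. The normalization of $\operatorname{tr}K(0,0)$ forces $c=1$. The Christoffel–Darboux formula now gives
$$
K(\zeta',\zeta)=\kappa\,\frac{J-T(\zeta')JT(\zeta)^T}{\zeta'-\zeta}\longrightarrow\int_0^1e^{(\zeta'-\zeta)sJ}ds, \tag{3.7}
$$
locally uniformly on $\mathbb C^2$.

By (2.5), for every $f\in\ell^2$,
$$
(\mathcal V_a\chi f)(p)=(2\pi)^{-1/2}B(p)\sum_{j\in\Lambda}f_j\phi_j(p). \tag{3.8}
$$
We draw two conclusions.

- **(a)** For $\zeta\in\mathbb C$ and $\xi\in\mathbb C^2$, the vector $\chi\phi(\zeta)^T\xi$ converges strongly to $\mathbf 1_{(0,1)}e^{-\zeta sJ}\xi$. Indeed, (3.7) and (3.8) give convergence of the norms and local convergence in measure.
- **(b)** If $f$ converges weakly to $v$, then $\chi f$ converges weakly to $\mathbf 1_{(0,1)}v$. Indeed, by (a) the sum in (3.8) tends to $\int_0^1e^{psJ}v(s)\,ds$ for each $p$.

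By (a), $\operatorname{Tr}\chi(1+H_\varepsilon^2)^{-1}$ is bounded below. By (2.4), it is at most $C_\eta\ell\varepsilon^{1-\eta}$. Hence $\varepsilon=\ell^{-1+o(1)}$.

**Step 2. Low energies.** By (2.4), for $0<t\le1$,
$$
\nu([-t,t])\le2\pi t\,Y^{-1/2}Y_a(it\varepsilon)Y^{-1/2}\le4\pi t^{3/4}I .
$$
Together with (3.6), this gives
$$
\operatorname{Tr}\chi\mathbf 1_{[-t,t]}(H_\varepsilon)=\frac1{2\pi}\sum_{j\in\Lambda}\int_{[-t,t]}\phi_j(p)^T\nu(dp)\phi_j(p)\le Ct^{3/4}.
$$
Taking one small $t$, and then summing over dyadic $t$, we obtain
$$
|H_\varepsilon|_\Lambda\ge c>0,\qquad\big\|\chi|H_\varepsilon-iy|^{-1}\chi\big\|\le C|y|^{-1/4}\quad(0<|y|\le1). \tag{3.9}
$$

**Step 3. The limit of $\mathcal N$.** For $r=1,2$, set
$$
f_0^r=\chi\phi(0)^Te_r,\qquad g^r=-(|H_\varepsilon|_\Lambda)^{-1}\chi Uf_0^r,\qquad f^r=f_0^r+H_\varepsilon g^r .
$$
Then $f^r\in\mathcal N$ and $q(f^r)=q(f_0^r)$. Therefore
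$$
\det(q(f^1),q(f^2))=\frac{\det K(0,0)}{\varepsilon\kappa}=\frac{1+o(1)}\varepsilon . \tag{3.10}
$$
By (3.9), the vectors $(1+|H_\varepsilon|)^{1/2}g^r$ are bounded. Along a subsequence, $g^r$ converges weakly to some $g_\infty^r\in H^{1/2}(\mathbb R)$. By (b), this limit is supported in $[0,1]$.

For real $y\ne0$, define
$$
F^r(y)=(H_\varepsilon-iy)^{-1}Uf^r=\frac{U}{H_\varepsilon-iy}f_0^r+\frac{|H_\varepsilon|}{H_\varepsilon-iy}g^r . \tag{3.11}
$$
This vector converges weakly to
$$
F_\infty^r=(D-iy)^{-1}\operatorname{sgn}(D)f_\infty^r,\qquad f^r_\infty=\mathbf 1_{(0,1)}e_r+Dg_\infty^r .
$$

Since $\chi Uf^r=0$, there is $c^r(y)\in\mathbb C^2$ with $F^r_j=\phi_j(iy)^Tc^r(y)$ for $a\le j\le b$. The vectors $c^r(y)$ are bounded by (3.7). By (a) and (b), they converge to limits $c_\infty^r(y)$, and
$$
F_\infty^r(s)=e^{-iysJ}c_\infty^r(y)\qquad(0<s<1).
$$
Applying $D-iy$, we find that $\operatorname{sgn}(D)f_\infty^r=0$ on $(0,1)$.

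This equation determines $g_\infty^r$. The difference $g$ of two solutions satisfies $|D|g=0$ on $(0,1)$. Functions in $C_c^\infty(0,1)$ are dense among the $H^{1/2}$ functions supported in $[0,1]$. So $\langle g,|D|g\rangle=0$, and $g=0$.

Up to sign, $\operatorname{sgn}D$ is $J$ times the Hilbert transform. The Hilbert transform of the arcsine density vanishes on $(0,1)$. Hence
$$
f_\infty^r(s)=\frac{\mathbf 1_{(0,1)}(s)}{\pi\sqrt{s(1-s)}}\,e_r,\qquad\hat f_\infty^r(p)=(2\pi)^{-1/2}\,\mathsf J_0(p/2)\,e^{pJ/2}e_r,
$$
where $\mathsf J_0$ is the Bessel function. The corresponding $g^r_\infty$ is admissible, because the density has mass one and $\mathsf J_0(p)=O(|p|^{-1/2})$.

Fourier inversion at $s=1/2$ gives
$$
F_\infty^r(1/2)=\frac1\pi\int_0^\infty\frac{p\,\mathsf J_0(p/2)}{p^2+y^2}\,dp\;e_r=\frac1\pi\mathsf K_0(|y|/2)\,e_r,
$$
where $\mathsf K_0$ is the modified Bessel function. As $\det e^{-iyJ/2}=1$, we conclude that
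$$
\Delta(y):=\det(c^1(y),c^2(y))\longrightarrow\pi^{-2}\mathsf K_0(|y|/2)^2 . \tag{3.12}
$$

**Step 4. The boundary form.** We have $U=\pi^{-1}\int_{\mathbb R}R(iy)\,dy$, as a strong limit of symmetric truncations. Also $[R,Q_a]=-R\Gamma_aJ\Gamma_a^*R$ and $\Gamma_a^*F^r=\sqrt\varepsilon\,Y^{1/2}c^r$. Since $R$ is a symmetric matrix, (3.2) becomes
$$
\Omega(f^1,f^2)=-\frac\kappa\pi\int_{\mathbb R}\Delta(y)\,dy .
$$

To pass to the limit, we use Hadamard's inequality for the Gram matrix of $\chi F^1,\chi F^2$:
$$
|\Delta(y)|^2\det K(-iy,iy)\le\|\chi F^1\|^2\|\chi F^2\|^2 .
$$
For $|y|\le1$, (3.7), (3.9), and (3.11) give $|\Delta(y)|\le C|y|^{-1/2}$.

For $|y|\ge1$, (3.11) and the energy bound on $g^r$ give $\|F^r\|\le C|y|^{-1/2}$. By the Cauchy–Binet formula,
$$
\det K(-iy,iy)=(\varepsilon\kappa)^2\sum_{a<j<j'<b}\big|\det(H_{(j,j')}-i\varepsilon y)\big|^2,
$$
where $H_{(j,j')}$ is the restriction to the sites strictly between $j$ and $j'$. This is a polynomial in $y^2$ with nonnegative coefficients. By (3.7), it converges locally uniformly in $\mathbb C$ to $(\sinh y/y)^2$. Its coefficient of $y^2$ therefore tends to $1/3$, so eventually it is at least $y^2/4$ for all real $y$. Thus $|\Delta(y)|\le Cy^{-2}$.

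Dominated convergence, (3.12), and the identity $\int_0^\infty\mathsf K_0^2=\pi^2/4$ give $\Omega(f^1,f^2)\to-1/\pi$. We insert this and (3.10) into (3.1). ∎

**Remark 3.1.** For $V=0$ and $E=0$ one has $\varepsilon\sim2/\ell$. The Fisher–Hartwig formula gives $\det(|H|_\Lambda)\sim G(3/2)^4(\ell/2)^{1/2}$, where $G$ is the Barnes function. Proposition 3.3 then yields $2\rho\sim0.588\ldots\,\ell^{-1/2}$, in agreement with [Mc].

*Proof of Theorem 1.4.* By Lemma 2.1, $0$ is not an eigenvalue. Since $\omega(\varepsilon)\to0$, we have $t=\log\ell+O_\eta(1)$ in Proposition 3.2. So (3.4) gives $\rho\le\ell^{-1/2+o(1)}$.

By (3.5) and Lemma 2.4, $\det(|H|_\Lambda)\ge\ell^{1/2-o(1)}$. Proposition 3.3 now gives $\rho\ge\ell^{-1/2-o(1)}$. All these estimates have the stated uniformity. ∎

## 4. Proofs of the ergodic and quasiperiodic results

### 4.1. Proof of Theorem 1.2

By Kotani's theorem [Ko, Si], $H$ is almost surely reflectionless on $\{L=0\}$. Part (1) therefore follows from Theorem 1.4.

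For part (2), let $L(E)>0$. By Oseledets' theorem, there are almost surely two independent solutions at energy $E$, decaying exponentially at $+\infty$ and at $-\infty$ respectively. So $E$ is not an eigenvalue, and there are unique $\psi_j\in\ell^2$ with $(H-E)\psi_j=\delta_j$. The spectral theorem gives
$$
\|R(E+iy)\delta_j\|\le\min\{\|\psi_j\|,|y|^{-1}\}.
$$

The sequence $x_j=\log(1+\|\psi_j\|+\|\psi_{j+1}\|)$ is stationary. It has bounded increments, because $\psi_{j+1}+\psi_{j-1}+(V_j-E)\psi_j=\delta_j$. By the ergodic theorem $x_j/j$ converges almost surely, and by recurrence the limit is zero.

Let $z=E+iy$ with $y>0$. Then
$$
\|\chi_+R(z)\chi_-\|=\frac{\|\chi_+u^+\|\,\|\chi_-u^-\|}{|w|},\qquad\det(z-H_\Lambda)=\frac{u_a^-u_b^+-u_a^+u_b^-}{w}.
$$
Multiplying and regrouping the factors gives
$$
\|\chi_+R(z)\chi_-\|\,|\det(z-H_\Lambda)|\le2\|R(z)\delta_a\|\,\|R(z)\delta_b\| .
$$
Since $|\det(z-H_\Lambda)|\ge|\det(E-H_\Lambda)|$, integration in $y$ yields
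$$
\|\chi_+U\chi_-\|\,|\det(E-H_\Lambda)|\le\frac8\pi\sqrt{\|\psi_a\|\,\|\psi_b\|}.
$$

The norm $\|\chi_+U\chi_-\|$ does not decrease when $a$ is replaced by $a+1$, or $b$ by $b-1$. The four determinants obtained in this way are, up to sign, the entries of the transfer matrix across $\Lambda$. For $a=0$ and $b=\ell$, the largest has modulus $e^{(L(E)+o(1))\ell}$ almost surely. The claim follows from (3.3). ∎

### 4.2. Proof of Theorem 1.1

For the AMO, $L(E)\ge\max\{0,\log\lambda\}$ for all $E$, with equality on $\Sigma$ [BJ]. Part (2) follows from Theorem 1.2.

Let $\lambda<1$. By Kotani's theorem, $H$ is reflectionless on $\Sigma$ for almost every $\theta$. This property is preserved under bounded pointwise limits of potentials [Re], so it holds for every $\theta$; see also [Av, Theorem 2.2].

Theorem 1.4 therefore applies at every density point of $\Sigma$. The remaining points of $\Sigma$ form a null set. Since $N$ is absolutely continuous [AD], they correspond to a null set of fillings. ∎

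### 4.3. Proof of Theorem 1.3

Put $\mathsf g=|\log\lambda|$. For $l\ne0$, let $G_l=(E_l^-,E_l^+)$ be the gap on which $N=l\alpha \bmod 1$, and let $\gamma_l$ be its length. Let $E_0^\pm$ be the extreme points of $\Sigma$. We use two known results.

First, by Ge, You, and Zhou [GYZ, Theorem 1.1], with the upper bound from [LYZZ],
$$
\gamma_l=e^{-(\mathsf g+o(1))|l|}. \tag{4.1}
$$
Second, the residue expansion of Wang and Zhou [WZ, Corollary 2.1 and Section 4.1], averaged over $\theta$, gives
$$
N'(x)\le\sum_{j\in\mathbb Z}\mathsf w_j\big(|x-E_j^-|^{-1/2}+|x-E_j^+|^{-1/2}\big),\qquad\mathsf w_j\le Ce^{-(\mathsf g/2-o(1))|j|}. \tag{4.2}
$$
In particular, $N$ is $\frac12$-Hölder. So edges with distinct labels $j,l$ are at distance at least $c|j-l|^{-2\tau}$.

*Proof of (1).* Fix $\delta(E)<c'<\mathsf g$, and put $d_l=\operatorname{dist}(E,G_l)>0$. Suppose that $d_l\le e^{-c'|l|}$ for some large $|l|$. We integrate (4.2) between $E$ and $G_l$.

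- The term $j=l$ contributes at most $C\mathsf w_l\sqrt{d_l}\le Ce^{-c'|l|}$.
- The other terms with $|j|\le2|l|$ contribute at most $C|l|^\tau d_l$.
- The terms with $|j|>2|l|$ contribute at most $Ce^{-c'|l|}$.

Thus $\|N(E)-l\alpha\|_{\mathbb R/\mathbb Z}\le C|l|^\tau e^{-c'|l|}$. This can hold for only finitely many $l$. Hence $\sum_l\gamma_l/d_l<\infty$, by (4.1). For small $r$,
$$
|(E-r,E+r)\setminus\Sigma|\le\sum_{d_l<r}\gamma_l\le r\sum_{d_l<r}\frac{\gamma_l}{d_l}=o(r).
$$
So $E$ is a density point of $\Sigma$, and Theorem 1.4 applies.

*Proof of (2).* For almost every $\theta$, $E$ is not an eigenvalue. Fix $\mathsf g<\mathsf g'<\delta'<\delta(E)$ and a small $\eta>0$. Let $l$ run through an infinite sequence with $\|N(E)-l\alpha\|_{\mathbb R/\mathbb Z}\le e^{-\delta'|l|}$. Take $a=0$ and $b=\ell=\lceil e^{\mathsf g'|l|}\rceil$.

We first bound all but the smallest singular value of $A$. By Hölder continuity, the edges with labels $j\ne l$, $|j|\le2|l|$, are at distance at least $c|l|^{-2\tau}$ from $E$. The remaining gaps have total length at most $e^{-(\mathsf g-\eta/2)|l|}$. Hence, at the energy $E$, we have $\omega(\varepsilon)\to0$ uniformly for
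$$
e^{-(\mathsf g-\eta)|l|}\le\varepsilon\le e^{-\eta|l|}.
$$
In this range $\varepsilon\ell\to\infty$. By (3.4),
$$
s_1\cdots s_{\ell-1}\le C_\eta e^{-(1/2-\eta)(\mathsf g-2\eta)|l|}. \tag{4.3}
$$

Next, let $E'$ be the midpoint of $G_l$, and let $U',A',\mathcal N'$ correspond to $E'$. By the Combes–Thomas estimate and (4.1),
$$
\beta:=\|\chi_+U'\chi_-\|\le C\gamma_l^{-C}e^{-c\gamma_l\ell},
$$
which is smaller than every power of $1/\ell$.

By (3.3), the map $f\mapsto(f_b,(U'f)_b)$ on $\mathcal N'$ has determinant at most $\beta$ in modulus. So some unit vector $f\in\mathcal N'$ satisfies $|f_b|,|(U'f)_b|\le\sqrt\beta$. Then $\|A'(f-f_b\delta_b)\|\le2\sqrt\beta$. Hence the smallest singular value of $A'$ is at most $3\sqrt\beta$.

Let $I$ be the interval between $E$ and $E'$. Then
$$
\|A-A'\|\le2\sum_{j=0}^\ell\langle\delta_j,\mathbf 1_I(H)\delta_j\rangle .
$$
The mean of the right side over $\theta$ is $2(\ell+1)|N(E)-N(E')|$. Since $0<N(E)<1$, this is at most $2(\ell+1)e^{-\delta'|l|}$ for large $|l|$. By the Borel–Cantelli lemma, for almost every $\theta$ and all large $|l|$ in our sequence,
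$$
s_\ell\le3\sqrt\beta+l^2\ell e^{-\delta'|l|}.
$$

Together with (4.3), this gives
$$
\liminf_{\ell\to\infty}\frac{\log\rho(0,\ell)}{\log\ell}\le\frac{\mathsf g'-\delta'-(\frac12-\eta)(\mathsf g-2\eta)}{\mathsf g'} .
$$
Let $\eta\downarrow0$, $\mathsf g'\downarrow\mathsf g$, and $\delta'\uparrow\delta(E)$ along sequences. ∎
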